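# Sharp decoupling for all translation–dilation invariant systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp $\ell^qL^p$ decoupling exponent, $2\le q\le p<\infty$, of every translation–dilation invariant system of polynomials, in any degree and any number of variables. This answers a question of Guo and Zorin-Kranich. We deduce a decoupling theorem for smooth manifolds of arbitrary dimension and codimension. We also obtain the sharp analogue of Vinogradov's mean value theorem for every invariant system of monomials and every invariant system in two variables. The proof is an entropy argument. It uses no earlier decoupling theorem, no Kakeya inequality and no induction on the degree.

## 1. Introduction

Fix $2\le q\le p<\infty$. The *spectrum* of a function is the support of its Fourier transform, and $B_\rho$ is the closed ball of radius $\rho$ about $0$. Let $\Psi:[0,1]^d\to\mathbb R^n$ be continuous, let $\delta<1$ be dyadic, and let $\theta$ run over the dyadic cubes of side $\delta$ in $[0,1)^d$. Let $\mathrm{Dec}(\Psi;\delta,\rho)$ be the least $D$ such that
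$$\Big\|\sum_\theta f_\theta\Big\|_p\le D\Big(\sum_\theta\|f_\theta\|_p^q\Big)^{1/q}\tag{1.1}$$
for all Schwartz functions $f_\theta$ with spectrum in $\Psi(\theta)+B_\rho$.

A *translation–dilation invariant (TDI) space* is a space $V=V_0\oplus\dots\oplus V_k$ that is closed under partial differentiation, where $V_j$ consists of real forms of degree $j$ in $d$ variables. We assume that $V_1$ contains all linear forms, since otherwise $V$ depends on fewer variables. Let $\Phi=(\Phi_1,\dots,\Phi_n)$ be a homogeneous basis of $V_1\oplus\dots\oplus V_k$, and put $\mathcal K(V)=\sum_j j\dim V_j$. If $\Phi$ has integer coefficients, $J_s(N)$ denotes the number of solutions of
$$\Phi(x_1)+\dots+\Phi(x_s)=\Phi(y_1)+\dots+\Phi(y_s),\qquad x_i,y_i\in\{1,\dots,N\}^d .$$

### Previous results

Bourgain and Demeter proved sharp decoupling for hypersurfaces with nonzero curvature [2, 4]. Motivated by Bourgain's work on the zeta function [1], they then treated surfaces in $\mathbb R^4$ [3], the first case that is neither a curve nor a hypersurface. The main TDI cases settled since are:

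- $d=1$, by Bourgain, Demeter and Guth [6] (see also Wooley [20]);
- all monomials of degree at most $k$, by Guo and Zhang [13], following [5];
- the monomials $t^{\mathbf i}$ with $i_l\le k_l$ and $|\mathbf i|\le k$, by Guo and Zorin-Kranich [14];
- the derivatives of a binary cubic form, by Guo [11];
- all systems of degree $k=2$, by Guo, Oh, Zhang and Zorin-Kranich [12].

For general TDI systems, Parsell, Prendiville and Wooley [18] proved $J_s(N)\lesssim_\epsilon N^{2sd-\mathcal K(V)+\epsilon}$ for $s\ge n(k+1)$.

Decoupling for general monomial TDI systems, and for general TDI systems, is posed as an open problem in [14, §1.5]. It is shown there that the transversality condition needed for the method of [6] already fails for $(t_1,t_2,t_1^2,t_1t_2,t_1^3)$.

### New results

For linear subspaces $L\subset H\subset\mathbb R^d$, let $V_j^{L,H}$ be the space of $P\in V_j$ whose restriction to $H$ is invariant under translations by $L$. Put
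$$\mathcal K(L,H)=\sum_{j=1}^k j\dim\big(V_j/V_j^{L,H}\big),$$
$$\gamma(V)=\max_{L\subset H\subset\mathbb R^d}\Big[\Big(\frac12-\frac1q\Big)\dim H+\frac{\dim L}2-\frac{\mathcal K(L,H)}p\Big].$$

**Theorem A.** *For every TDI space $V$ and every $\epsilon>0$,*
$$\delta^{-\gamma(V)}\le \mathrm{Dec}(\Phi;\delta,\delta^k)\lesssim_\epsilon\delta^{-\gamma(V)-\epsilon}.$$

For $q=2$ the exponent simplifies to $\max_H\big[\frac12\dim H-\frac1p\mathcal K(V|_H)\big]$.

TDI systems are the local models of general manifolds. Let $\Psi$ be a smooth immersion of a neighbourhood of $[0,1]^d$ into $\mathbb R^n$, and let $k\ge2$. Put $O_j(t)=\operatorname{span}\{\partial^\alpha\Psi(t):1\le|\alpha|\le j\}$ and
$$V^t=\mathbb R\oplus V_1^t\oplus\dots\oplus V^t_k,\qquad V_j^t=\big\{s\mapsto\langle x,(s\cdot\nabla)^j\Psi(t)\rangle:\ x\perp O_{j-1}(t)\big\}.$$

**Theorem B.** *Suppose that $\dim O_j(t)$ is constant for each $j<k$. Then every $V^t$ is a TDI space, and*
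$$\mathrm{Dec}(\Psi;\delta,\delta^k)\lesssim_\epsilon\delta^{-\gamma_*-\epsilon},\qquad \gamma_*=\max_{t\in[0,1]^d}\gamma(V^t).$$

For any smooth immersion, the hypothesis holds locally on an open dense set. The case $d=k=2$, $\dim V_2^t=2$, $q=p$ gives the exponent $\max(1-\frac2p,\,2-\frac8p)$ of [3]. The bound is attained by TDI manifolds. We do not claim that it is attained by every $\Psi$.

For $\mathbb F=\mathbb Q$ or $\mathbb R$, let
$$\beta_{\mathbb F}=\max_{L\subset H\text{ defined over }\mathbb F}\big[d+(s-1)\dim H+s\dim L-\mathcal K(L,H)\big].$$

**Theorem C.** *If $\Phi$ has integer coefficients, then $N^{\beta_{\mathbb Q}}\lesssim J_s(N)\lesssim_\epsilon N^{\beta_{\mathbb R}+\epsilon}$ for every integer $s\ge1$. Moreover:*

1. *If $V$ is spanned by monomials, then $\beta_{\mathbb Q}=\beta_{\mathbb R}$, and the maximum is attained at coordinate subspaces.*
2. *If $d=2$, then $\beta_{\mathbb Q}=\beta_{\mathbb R}=\max\{2s,\ 3s-\mathcal K(V)+\frac12k'(k'+1),\ 4s-\mathcal K(V)\}$. Here $k'$ is the largest degree of a power of a nonzero rational linear form that lies in $V$.*
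3. *For every system, $J_s(N)\lesssim_\epsilon N^{2sd-\mathcal K(V)+\epsilon}$ when $2s\ge\max\{\mathcal K(V)+1,\,k(k+1)\}$.*

For the example of [14] above, $J_s(N)=N^{\max(2s,\,3s-3,\,4s-9)+o(1)}$. Part 3 at least halves the threshold of [18]. We do not determine the exponent of $J_s$ when $\beta_{\mathbb Q}<\beta_{\mathbb R}$.

### Method

From a near-extremizer of (1.1) we build a random point $X$ and a random frequency cube. We record the entropy of $X$ after adding Gaussian noise, with one scale parameter for each degree. This entropy is submodular in the $k$ parameters. Averaging over just two directions in parameter space forces it to become *linear* (Section 6). Linearity makes the error term in a Brascamp–Lieb inequality vanish (Section 3). What remains is a maximum over TDI subspaces of $V$, so no transversality condition on $V$ is needed.

We use the broad–narrow decomposition of Bourgain and Guth [7], applied from fine to coarse scales like the pruning in [15], and the iteration of Pramanik and Seeger [19]. Section 3 is in the spirit of entropic [8] and scale-dependent [17] Brascamp–Lieb inequalities. The latter were used for quadratic decoupling in [12].

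Implicit constants may depend on $\Phi,p,q$. For positive definite matrices, $\le$ and $\asymp$ refer to the associated quadratic forms.

## 2. Rescaling and the lower bound

Identify $x\in\mathbb R^n$ with the polynomial $\langle x,\Phi(\cdot)\rangle$ modulo constants. Physical space is then $E=V/V_0$. It is the orthogonal sum of the spaces $E_j\cong V_j$, $1\le j\le k$.

Define $G_{t,r}:E\to E$ by $G_{t,r}x=x(t+r\,\cdot)$. Then
$$\Phi(t+rs)=\Phi(t)+G_{t,r}^*\Phi(s),\qquad G_{s,\rho}G_{t,r}=G_{t+rs,r\rho}.$$
For bounded $t$ and $0<r\le1$ we have $r^k|x|\lesssim|G_{t,r}x|\lesssim r|x|$. For a cube $\tau=t+r[0,1)^d$ with *corner* $t$, put
$$G_\tau=G_{t,r},\qquad |x|_\tau=|G_\tau x|,\qquad U_\tau(A)=\Phi(t)+G_\tau^*B_A .$$
The affine map $\mathcal A_{t,r}\xi=(G_{t,r}^*)^{-1}(\xi-\Phi(t))$ sends $U_\theta(A)$ onto $U_{(\theta-t)/r}(A)$. We call this *rescaling*.

Let $A_0=2+\max_{[0,1]^d}|\Phi|$, so that $\Phi(\tau)\subset U_\tau(A_0-2)$. If $\tau'\subset\tau$ and the ratio of their sides is small enough, rescaling gives
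$$|x|_{\tau'}\le|x|_\tau,\qquad U_{\tau'}(A_0)\subset U_\tau(A_0-1).\tag{2.1}$$

For any continuous $\Psi$ define
$$\Gamma(\Psi)=\inf_{\delta,\rho}\frac{\log\mathrm{Dec}(\Psi;\delta,\rho)}{\log(1/\delta)}\ge0 .$$
Composing $\Psi$ with an injective linear map does not increase $\Gamma(\Psi)$, by a change of variables and Fubini's theorem. Write $\Gamma=\Gamma(\Phi)$ and $\gamma=\gamma(V)$.

**Lemma 2.1.** *Let $\mathcal C\subset C([0,1]^d;\mathbb R^n)$ be compact, with $\Gamma(\Psi)\le\beta$ for all $\Psi\in\mathcal C$. Let $(f_\theta)$ be Schwartz functions indexed by the dyadic cubes of side $\delta$. Suppose that for each dyadic cube $\tau=t+r[0,1)^d$ with $\delta\le r\le1$ there are $\Psi\in\mathcal C$ and an invertible affine map which sends the spectrum of each $f_\theta$, $\theta\subset\tau$, into*
$$\Psi\big((\theta-t)/r\big)+B_{A(r+\delta/r)}.$$
*Then (1.1) holds for these functions with $D\lesssim_{\epsilon,A,\mathcal C}\delta^{-\beta-\epsilon}$.*

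*Proof.* Each $\Psi\in\mathcal C$ has a dyadic $K\ge2$ and a $\rho>0$ with $\mathrm{Dec}(\Psi;1/K,2\rho)\le K^{\beta+\epsilon}$. The same bound, with $\rho$ in place of $2\rho$, holds for all maps within $\rho$ of $\Psi$. By compactness there are $K_0,\rho_0$ such that every $\Psi\in\mathcal C$ satisfies $\mathrm{Dec}(\Psi;1/K,\rho_0)\le K^{\beta+\epsilon}$ for some $2\le K\le K_0$.

Fix a dyadic $r_0\le\min(1/K_0,\rho_0/(2A))$. We claim that if $\tau$ has side $r\le r_0$, the functions $f_\theta$, $\theta\subset\tau$, decouple with constant $r_0^{-d}(r/\delta)^{\beta+\epsilon}$. For $r\le\delta/r_0$ this follows from the triangle inequality. Otherwise $A(r+\delta/r)\le\rho_0$, so we may decouple into cubes of side $r/K$ at cost $K^{\beta+\epsilon}$ and use induction on $r$. Finally, sum over the cubes of side $r_0$. ∎

We prove Theorem A by induction on $d$. If $d\ge2$, we assume it from now on in dimension $d-1$.

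**Lemma 2.2.** *Suppose that $f_\theta$ has spectrum in $U_\theta(A)$.*

*(a) Inequality (1.1) holds with $D\lesssim_{\epsilon,A}\delta^{-\Gamma-\epsilon}$.*

*(b) If $f_\theta=0$ unless the corner of $\theta$ is within $C_0\delta$ of a given affine hyperplane, then (1.1) holds with $D\lesssim_{\epsilon,A,C_0}\delta^{-\gamma-\epsilon}$, uniformly in the hyperplane.*

*Proof.* For (a), apply Lemma 2.1 with $\mathcal C=\{\Phi\}$ and the maps $\mathcal A_{t,r}$.

Part (b) is trivial for $d=1$, because $\gamma\ge0$. For $d\ge2$, permute coordinates so that the hyperplane is the graph of $l(u)+l_0$, where $u\in\mathbb R^{d-1}$ and $l$ is linear with coefficients in $[-1,1]$. After splitting into $O(1)$ families, at most one relevant cube lies above each $\delta$-cube of $[0,1)^{d-1}$.

Apply Lemma 2.1 in dimension $d-1$ to the compact family of all such maps $u\mapsto\Phi(u,l(u))$. For a cube with corner $u$ and side $r$, use $\mathcal A_{t,r}$ with $t=(u,l(u)+l_0)$. The components of each map in the family span, together with $1$, the restriction $V|_\Pi$ to a linear hyperplane $\Pi$. By induction its exponent is at most $\gamma(V|_\Pi)\le\gamma$. ∎

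Since $\Phi(\theta)+B_{\delta^k}\subset U_\theta(O(1))$, part (a) and the definition of $\Gamma$ reduce Theorem A to the equality $\Gamma=\gamma$.

**Lemma 2.3.** $\Gamma\ge\gamma$.

*Proof.* Fix $L\subset H$, of dimensions $l$ and $h$, and let $t_*$ be the centre of the unit cube. Consider the points $t=t_*+u+v$, where $u\in L$ and $v\in H\cap L^\perp$ run over cubic lattices of spacing $2\sqrt d\,\delta$, with $|u|,|v|\le1/5$. These points lie in distinct $\delta$-cubes.

Let $W\subset E$ consist of the polynomials whose restriction to $t_*+H$ is $L$-invariant. Put
$$\Omega_t=\{x:|G_{t,\delta}x|\le1\}+(W\cap B_{\delta^{-k}}).$$
The map $G_{t,1}$ sends $W$ to $\bigoplus_jV_j^{L,H}$, so $|\Omega_t|\asymp\delta^{-k\dim W-\mathcal K(L,H)}$.

Choose a real Schwartz function $\varphi_t$ with spectrum in the polar body of $\Omega_t$, with $\varphi_t\ge1$ on $\Omega_t$ and $\|\varphi_t\|_p^p\lesssim|\Omega_t|$. Let $f_t(x)=\varepsilon_v e^{2\pi i\langle x,\Phi(t)\rangle}\varphi_t(x)$, with independent random signs $\varepsilon_v$. Its spectrum lies in $U_\theta(O(1))$, where $\theta\ni t$.

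Let $x=x'+x''$ with $x'\in W\cap B_{\delta^{-k}}$ and $x''\in W^\perp\cap B_c$, for a small constant $c$. Since $\langle x',\Phi(t)\rangle$ does not depend on $u$, we have $|\sum_uf_t(x)|\gtrsim\delta^{-l}$ for each $v$. Hence $\mathbb E|\sum_tf_t(x)|^2\gtrsim\delta^{-h-l}$. As $p\ge2$, some choice of signs gives
$$\Big\|\sum_tf_t\Big\|_p\gtrsim\delta^{-(h+l)/2-k\dim W/p}.$$
On the other hand, $(\sum_t\|f_t\|_p^q)^{1/q}\lesssim\delta^{-h/q-(k\dim W+\mathcal K(L,H))/p}$. Now compare with Lemma 2.2(a). ∎

## 3. An entropic Brascamp–Lieb inequality

We write $h$, $\mathbf H$ and $\mathbf I$ for differential entropy, Shannon entropy and mutual information. We use the chain rule and the data processing inequality freely [9]. All random vectors have finite second moments. The symbol $Z_S$ denotes a new independent centred Gaussian vector with covariance $S$. Put $\operatorname{ld}S=\frac12\log\det S$.

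For a random vector $X$ in $E$, let $\phi(S)=h(X+Z_S)$. For $S>0$ and $A,B\ge0$,
$$0\le\phi(S+A)-\phi(S)\le\operatorname{ld}(S+A)-\operatorname{ld}S,\tag{3.1}$$
$$\phi(S+A+B)-\phi(S+B)\le\phi(S+A)-\phi(S).\tag{3.2}$$
Indeed, $\phi(S+A)-\phi(S)=\mathbf I(Z_A;X+Z_S+Z_A)$, and $\phi(S)-\operatorname{ld}S=\mathbf I(X;X+Z_S)+\text{const}$. Both are nonincreasing in $S$ by data processing. Inequality (3.2) is the submodularity of Kaimanovich and Vershik [16]. By (3.1), $\phi$ is continuous, and
$$S\asymp S'\ \Longrightarrow\ \phi(S)=\phi(S')+O(1).\tag{3.3}$$

Let $\sigma=\log R\ge1$. For a subspace $W\subset E$ with orthogonal projection $P_W$, put
$$\Delta_X(W)=\phi(I+R^2P_W)-\phi(I).$$
Let $E_j(t)=G_{-t,1}E_j$ be the space of polynomials that are homogeneous of degree $j$ about $t$. Note that $E_1(t)=E_1$. For a function $\Delta$ on subspaces, define
$$\operatorname{gain}_t\Delta=\frac12\Delta(E_1)-\frac1p\sum_jj\,\Delta(E_j(t)),\qquad \operatorname{def}_t\Delta=\sum_j\Delta(E_j(t))-\Delta(E).$$
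Finally, put
$$\kappa=\max_L\Big[\frac{\dim L}2-\frac{\mathcal K(L,\mathbb R^d)}p\Big],\qquad\text{so that}\quad\Big(\frac12-\frac1q\Big)d+\kappa\le\gamma .\tag{3.4}$$

**Proposition 3.1.** *There is a constant $C_*$ with the following property. If $s_0,\dots,s_d\in[0,1]^d$ span a simplex of volume $\nu>0$, then, uniformly in $X$,*
$$\frac1{d+1}\sum_{i=0}^d\big[\operatorname{gain}_{s_i}\Delta_X-C_*\operatorname{def}_{s_i}\Delta_X\big]\le\kappa\sigma+O\big(\sqrt\sigma+\log(1/\nu)\big).\tag{3.5}$$

We first treat a determinantal model. For a positive definite form $Q$, let $\Delta_Q(W)=\operatorname{ld}(Q|_W)$, computed in an orthonormal basis of $W$.

**Lemma 3.2.** *If $C_*\ge1$ is large enough, then (3.5) holds for $\Delta_Q$ whenever $I\le Q\le2R^2I$.*

*Proof.* Let $t\in[0,1]^d$, and choose a $Q$-orthonormal basis of each $E_j(t)$. The maps $G_{\pm t,1}$ are bounded, so the union of these bases spans a parallelepiped of $Q$-volume $\asymp\exp(-\operatorname{def}_t\Delta_Q)$. Hadamard's inequality gives $\operatorname{def}_t\Delta_Q\ge-O(1)$. By Cramer's rule, the projections of the decomposition $E=\bigoplus_j E_j(t)$ have $Q$-operator norm $\lesssim\exp(\operatorname{def}_t\Delta_Q)$.

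The same bound follows for the Euler operator $D_t=(\,\cdot-t)\cdot\nabla$, which equals $j$ on $E_j(t)$. Now $D_{s_0}-D_{s_i}=(s_i-s_0)\cdot\nabla$. Each coordinate vector is a combination of the $s_i-s_0$ with coefficients $O(1/\nu)$. Hence $\partial_1,\dots,\partial_d$ have $Q$-norm at most $e^\omega$, where
$$\omega=C+\log(1/\nu)+\sum_i\operatorname{def}_{s_i}\Delta_Q\ge1$$
for a suitable constant $C$. Thus $G_{\pm t,1}=\exp(\pm t\cdot\nabla)$ has $Q$-norm $\lesssim e^{k\omega}$, and
$$\operatorname{gain}_t\Delta_Q=\operatorname{gain}_0\Delta_Q+O(\omega).\tag{3.6}$$

Call a tuple of subspaces $W_j\subset E_j$ *invariant* if $\partial_lW_j\subset W_{j-1}$ for all $l$ and all $j\ge2$. Given such a tuple, let $L$ be the common kernel of the linear forms in $W_1$. For $P\in W_j$ and $v\in L$, all derivatives of order $j-1$ of $\partial_vP$ vanish, so $\partial_vP=0$. Thus $W_j\subset V_j^{L,\mathbb R^d}$, with equality for $j=1$. Therefore
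$$\frac12\dim(E_1/W_1)-\frac1p\sum_jj\dim(E_j/W_j)\le\kappa.\tag{3.7}$$

Call a tuple *almost invariant* if $\operatorname{dist}(\partial_lw,W_{j-1})\le\epsilon_0|w|$ for all $w\in W_j$, all $l$ and all $j\ge2$. By compactness of Grassmannians, we can fix $\epsilon_0\in(0,1)$ so that every almost invariant tuple has the same dimensions as some invariant tuple. Then (3.7) holds for almost invariant tuples too.

For $y\ge0$, let $W_j(y)$ be spanned by the eigenvectors of $Q|_{E_j}$ with eigenvalue at most $e^{2y}$. Then
$$\Delta_Q(E_j)=\int_0^\sigma\dim\big(E_j/W_j(y)\big)\,dy+O(1).$$
Suppose that no $Q|_{E_j}$ has an eigenvalue in $(e^{2y},\epsilon_0^{-2}e^{2y+2\omega}]$. This excludes a set of $y$ of measure $O(\omega)$. A unit vector $w\in W_j(y)$ satisfies $Q(\partial_lw)\le e^{2y+2\omega}$, so the tuple $(W_j(y))$ is almost invariant.

Integrating (3.7) in $y$ and using (3.6), we get $\operatorname{gain}_{s_i}\Delta_Q\le\kappa\sigma+O(\omega)$ for each $i$. Since each defect is at least $-O(1)$, this proves the lemma. ∎

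**Lemma 3.3.** *Let $N=\lceil\sqrt\sigma\,\rceil$. For every $X$ there are forms $Q_0,\dots,Q_{N-1}$ between $I$ and $2R^2I$ such that $\bar\Delta=\frac1N\sum_i\Delta_{Q_i}$ satisfies*
$$\Delta_X(E)\le\bar\Delta(E)+O(\sqrt\sigma),\qquad \Delta_X(W)\ge\bar\Delta(W)-O(\sqrt\sigma)\quad\text{for all }W.$$

*Proof.* Put $\phi_i=\phi-\frac iN\operatorname{ld}$ and $S_0=I$. For $1\le i\le N$ let $S_i=S_{i-1}+A_i$, where $A_i$ minimizes $\phi_i(S_{i-1}+A)$ over $0\le A\le R^2I$. By (3.1) we may take $A_N=R^2I$. Let $Q_i=I+R^2S_i^{-1}$, so that
$$\Delta_{Q_i}(W)=\operatorname{ld}(S_i+R^2P_W)-\operatorname{ld}S_i .$$

Comparison with $A=0$ gives $\phi_i(S_i)\le\phi_i(S_{i-1})$. Hence
$$\Delta_X(E)\le\phi(S_N)-\phi(S_0)\le\sum_{i=1}^N\frac iN(\operatorname{ld}S_i-\operatorname{ld}S_{i-1})=\frac1N\sum_{i=0}^{N-1}(\operatorname{ld}S_N-\operatorname{ld}S_i).$$
The first claim follows, since $S_N\le N(S_i+R^2I)$.

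For the second claim, note that
$$\phi_i(S_i+B)\ge\phi_i(S_i)-O(1)\qquad\text{for }0\le B\le2R^2I.\tag{3.8}$$
For $i=0$ this follows from (3.1). For $i\ge1$, compare with $A=(A_i+B)/3$ and use (3.3).

Write $S:S'=(S^{-1}+S'^{-1})^{-1}$. This operation is increasing in each argument, is at most each argument, and satisfies
$$\operatorname{ld}(S:S')+\operatorname{ld}(S+S')=\operatorname{ld}S+\operatorname{ld}S'.\tag{3.9}$$
Let $M=I+R^2P_W$ and $M_i=M:S_i$. Then $M_0\asymp I$ and $M_N\asymp M$, and $B_i=M_{i+1}-M_i$ lies between $0$ and $2R^2I$. Since $M_i\le S_i$, (3.2) and (3.8) give
$$\phi(M_{i+1})-\phi(M_i)\ge\phi(S_i+B_i)-\phi(S_i)\ge\frac iN\big(\operatorname{ld}(S_i+B_i)-\operatorname{ld}S_i\big)-O(1).$$
We have $S_i+B_i\ge\frac12(S_i+M_{i+1})$ and $S_i:M_{i+1}\le M_i$. So by (3.9), the last bracket is at least $\operatorname{ld}M_{i+1}-\operatorname{ld}M_i-O(1)$. Summation by parts yields
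$$\Delta_X(W)\ge\frac1N\sum_{i=0}^{N-1}(\operatorname{ld}M-\operatorname{ld}M_i)-O(N+\sigma/N).$$
Finally, $\operatorname{ld}M-\operatorname{ld}M_i=\operatorname{ld}(S_i+M)-\operatorname{ld}S_i\ge\Delta_{Q_i}(W)$ by (3.9). ∎

*Proof of Proposition 3.1.* On the left of (3.5), the terms $\Delta_X(E_j(s_i))$ have negative coefficients and $\Delta_X(E)$ has a positive coefficient. Apply Lemma 3.3, and then Lemma 3.2 to each $Q_i$. ∎

## 4. An extremizer that is broad at every scale

Assume for contradiction that $\Gamma>\gamma$. Fix an integer $m\ge1$. In Sections 4 and 5, implicit constants may also depend on $m$.

Let $R$ and $K$ be dyadic, with $K$ and $R/K$ large. For integers $0\le a\le m$, let $\mathcal P_a$ be the set of dyadic cubes of side $R^{-a}$ in $\tau_0=[0,1)^d$. For $a<m$, let $\mathcal P_{a+1/2}$ be the set of those of side $R^{-a}/K$. The *children* of a cube are its subcubes half a level further down.

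For an integer $a$, call children $\alpha_0,\dots,\alpha_d$ of $\tau\in\mathcal P_a$ *transverse* if, after rescaling $\tau$ to $\tau_0$, any points $s_i\in\alpha_i$ span a simplex of volume at least $K^{-d}$.

Let $\tau\in\mathcal P_a$ with $a\in\frac12\mathbb Z$, and let $f_\tau$ have spectrum in $U_\tau(A_0)$. Put
$$g_\tau=|f_\tau|^2*w_\tau,\qquad w_\tau(x)=|\det G_\tau|\,(1+|x|_\tau)^{-b_a},\qquad b_a=(n+1)(2m-2a+1).$$
Then
$$g_\tau(x+y)\le(1+|y|_\tau)^{b_a}g_\tau(x),\qquad |f_\tau|^2\lesssim g_\tau,\qquad\|g_\tau\|_{p/2}\lesssim\|f_\tau\|_p^2.\tag{4.1}$$
The middle bound follows by convolving with a reproducing kernel and applying Cauchy–Schwarz. The exponent $b_a$ drops by $n+1$ from a cube to its children. So by (2.1) and (4.1),
$$g*w_\tau\lesssim g\tag{4.2}$$
for any $g$ built from the $g_{\tau'}$, with $\tau'$ a child of $\tau$, by taking sums, maxima and minima.

Fix a Schwartz function $\psi\ge0$ with integral $1$ and spectrum in $B_{1/2}$. By Poisson summation, its $\mathbb Z^n$-translates sum to $1$. For $b>n$, the function $\chi=\psi*(1+|\cdot|)^{-b}$ has spectrum in $B_{1/2}$, has bounded derivatives, and satisfies $\chi\asymp(1+|\cdot|)^{-b}$.

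**Proposition 4.1.** *Along a sequence $R\to\infty$, with $K\to\infty$ and $K=R^{o(1)}$, there are Schwartz functions $f_\tau$ with spectrum in $U_\tau(A_0)$, one for each cube at each level, such that:*

*(a) $\|f_{\tau_0}\|_p\ge\frac14R^{m\Gamma}\big(\sum_{\theta\in\mathcal P_m}\|f_\theta\|_p^q\big)^{1/q}>0$.*

*(b) For each integer $a<m$, each $\tau\in\mathcal P_a$ and each $x\in E$, there are transverse children $\alpha_0,\dots,\alpha_d$ of $\tau$ with $g_\tau(x)\le K^{O(1)}\min_ig_{\alpha_i}(x)$.*

*(c) For each integer $a<m$ and each $\alpha\in\mathcal P_{a+1/2}$, $f_\alpha$ is the sum of the $f_{\tau'}$ over the children $\tau'$ of $\alpha$.*

*Proof.* By the definition of $\Gamma$, we can choose $f_\theta$, $\theta\in\mathcal P_m$, with $\|\sum f_\theta\|_p\ge\frac12R^{m\Gamma}$ and $\sum\|f_\theta\|_p^q=1$. We construct the other functions from fine to coarse scales, using (c) as the definition at half-integer levels.

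*Construction at an integer level.* Let $\tau\in\mathcal P_a$, and rescale it to $\tau_0$. For a child $\alpha$ and an affine hyperplane $\Pi$, write $\alpha\sim\Pi$ if the corner of $\alpha$ is within $C_0/K$ of $\Pi$. Here $C_0=C_0(d)$ is large. Put
$$\operatorname{Br}(x)=\min_\Pi\max_{\alpha\not\sim\Pi}g_\alpha(x).$$
For $z\in K^k\mathbb Z^n$, let $\Pi_z$ attain the minimum at $z$, and let $\psi_z=\psi(K^{-k}(\cdot-z))$. Define
$$f_\tau=\sum_z\psi_z\sum_{\alpha\not\sim\Pi_z}f_\alpha,\qquad f_\tau^{\rm nar}=\sum_z\psi_z\sum_{\alpha\sim\Pi_z}f_\alpha .$$
Both are Schwartz functions, with spectrum in $U_\tau(A_0)$ by (2.1). Their sum is $\sum_\alpha f_\alpha$.

*Proof of (b).* For $\alpha\not\sim\Pi_z$, (4.1) gives
$$|f_\alpha(x)|^2\lesssim(1+|x-z|)^{b_0}\operatorname{Br}(z)\le(1+|x-z|)^{2b_0}\operatorname{Br}(x).$$
Thus $|f_\tau|^2\le K^{O(1)}\operatorname{Br}$, and (4.2) gives $g_\tau\le K^{O(1)}\operatorname{Br}$.

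The corners of the cubes with $g_\alpha(x)\ge\operatorname{Br}(x)$ do not all lie within $C_0/K$ of one hyperplane. Choose $d+1$ of them that span a simplex of maximal volume. By maximality every height of this simplex exceeds $C_0/K$. So its volume is at least $(C_0/K)^d/d!$, and its barycentric coordinates have gradients at most $K/C_0$. Moving each vertex by at most $\sqrt d/K$ therefore multiplies the volume by $1+O_d(1/C_0)$. Hence the chosen cubes are transverse.

*Proof of (a).* Let $\chi_z=\chi(K^{-k}(\cdot-z))$ with $b=n+1$. Then $\psi_z\lesssim\chi_z^p$ and $\sum_z\chi_z^p\lesssim1$, and $\chi_zf_\alpha$ has spectrum in $U_\alpha(O(1))$. By Jensen's inequality, Lemma 2.2(b), and Minkowski's inequality (here we use $q\le p$),
$$\|f_\tau^{\rm nar}\|_p\lesssim\Big(\sum_z\Big\|\sum_{\alpha\sim\Pi_z}\chi_zf_\alpha\Big\|_p^p\Big)^{1/p}\lesssim_\epsilon K^{\gamma+\epsilon}\Big(\sum_\alpha\|f_\alpha\|_p^q\Big)^{1/q}.$$

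Let $\mathcal N_a=(\sum_{\tau\in\mathcal P_a}\|f_\tau\|_p^q)^{1/q}$ for integers $a$. Applying the rescaled Lemma 2.2(a) to each $f_\alpha$, and to $f_\tau+f_\tau^{\rm nar}$, we get
$$\Big(\sum_{\tau\in\mathcal P_a}\|f^{\rm nar}_\tau\|_p^q\Big)^{1/q}\lesssim_\epsilon K^{\gamma-\Gamma}R^{\Gamma+\epsilon}\mathcal N_{a+1},\qquad \mathcal N_a\lesssim_\epsilon R^{\Gamma+\epsilon}\mathcal N_{a+1}.$$
One more use of Lemma 2.2(a) gives
$$\Big\|\sum_\theta f_\theta-f_{\tau_0}\Big\|_p\le\sum_{a=0}^{m-1}\Big\|\sum_{\tau\in\mathcal P_a}f_\tau^{\rm nar}\Big\|_p\lesssim_\epsilon K^{\gamma-\Gamma}R^{m(\Gamma+\epsilon)}.$$
If $K\asymp R^\eta$ with fixed $\eta\in(0,1)$, take $\epsilon<\eta(\Gamma-\gamma)/m$. Then (a) holds for all large $R$. Now let $\eta\to0$ slowly. ∎

The next lemma is our only use of $L^2$ orthogonality. For an integer $a<m$, let $\mu_a$ be the centred Gaussian measure on $E_1$ with covariance $(R^{2a+2}-R^{2a})I$. For $\alpha\in\mathcal P_{a+1/2}$, let $\tilde g_\alpha$ be the sum of the $g_{\tau'}$ over the children $\tau'$ of $\alpha$.

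**Lemma 4.2.** $g_\alpha*\mu_a\lesssim\tilde g_\alpha$.

*Proof.* Let $r=R^{-a-1}$. On $E_1$ we have $G_{\tau'}=rI$. So for fixed $x$, the functions $E_1\ni y\mapsto f_{\tau'}(x+y)$ have spectra in balls of radius $A_0r$, whose centres are separated by $\gtrsim r$.

Construct $\chi$ as above on $E_1$, with $b=b_0$. The density of $\mu_a$ is $\lesssim r^d\chi(ry)^2$. By Proposition 4.1(c), Plancherel's theorem and (4.1),
$$(|f_\alpha|^2*\mu_a)(x)\lesssim\sum_{\tau'}\int_{E_1}|f_{\tau'}(x+y)|^2\,r^d\chi(ry)^2\,dy\lesssim\tilde g_\alpha(x).$$
Convolve with $w_\alpha$ and use (4.2). ∎

## 5. The entropy profile

Let $X$ have density proportional to $|f_{\tau_0}|^p$. We define nested random cubes $T_a\in\mathcal P_a$, starting from $T_0=\tau_0$. Given $X$ and $T_a$, with $a<m$ an integer:

1. Take the first tuple $(\alpha_0,\dots,\alpha_d)$, in a fixed ordering, that satisfies Proposition 4.1(b) at $X$.
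2. Put $T_{a+1/2}=\alpha_\iota$, with a new independent index $\iota$ uniform on $\{0,\dots,d\}$.
3. Choose $T_{a+1}$ among the children $\tau'$ of $T_{a+1/2}$ with probability proportional to $g_{\tau'}(X)$.

Each $g_\tau$ is bounded. By (4.1) it either vanishes identically or is bounded below by a multiple of a power of $1+|x|$. The chain visits only cubes of the second kind. So it is well defined, and all expectations below are finite. Write $T=T_m$. This cube determines all the $T_a$.

For $u\in\mathbb Z^k$, let $R^u$ act on $E_j$ as multiplication by $R^{u_j}$. Put $Z(t,u)=G_{-t,1}R^uZ_I$. This is Gaussian noise of size $R^{u_j}$ along $E_j(t)$. For integers $0\le b\le m$, let $t_b$ be the corner of $T_b$, and define
$$\mathcal E_b^R(u)=\frac1\sigma\big[h(X+Z(t_b,u)\mid T_b)-h(X+Z_I)\big],\qquad\sigma=\log R.$$
For fixed $u$ this is bounded in $R$, by (3.1), (3.3) and $\mathbf H(T)\le dm\sigma$. Pass to a subsequence along which $\mathcal E^R_b(u)\to\mathcal E_b(u)$ for all $b$ and $u$. Then $\mathcal E_0(0)=0$.

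Let $e_1,\dots,e_k$ be the standard basis of $\mathbb Z^k$. We use the notation
$$\mathbf 1=(1,\dots,1),\qquad\mathbf w=(1,2,\dots,k),\qquad u_{a,c}=a\mathbf w+c\mathbf 1,$$
$$\nabla_v\mathcal E(u)=\mathcal E(u+v)-\mathcal E(u),\qquad\operatorname{gap}(u)=\max\{0,\,u_2-u_1,\dots,u_k-u_{k-1}\}.$$

**Proposition 5.1.** *The functions $\mathcal E_b$ have the following properties, with $C_*$ and $C'$ independent of $m$.*

**(P1)** *$\nabla_{e_j}\mathcal E_b(u)$ lies in $[0,n]$ and is nonincreasing in each $u_i$ with $i\ne j$.*

**(P2)** *Let $b\le b'$. On the set $\{u:\operatorname{gap}(u)\le b\}$, the function $\mathcal E_b-\mathcal E_{b'}$ takes values in $[0,d(b'-b)]$ and is nonincreasing for the coordinatewise order.*

**(P3)** *For every integer $c\ge0$,*
$$m\Gamma\le\Big(\frac12-\frac1q\Big)dm+\frac12\mathcal E_m(0)+\frac12\sum_{a=0}^{m-1}\nabla_{e_1}\mathcal E_m(u_{a-c,c})-\frac1p\mathcal E_m(m\mathbf w).$$

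**(P4)** *For integers $0\le a<m$ and $c\ge0$, at the point $u_{a,c}$,*
$$\Big(\frac12\nabla_{e_1}-\frac1p\sum_jj\nabla_{e_j}\Big)\mathcal E_{a+1}\le\kappa+C_*\Big(\sum_j\nabla_{e_j}-\nabla_{\mathbf 1}\Big)\mathcal E_{a+1}+C'\,\nabla_{\mathbf 1}(\mathcal E_{a+1}-\mathcal E_a).$$

*Proof of (P1).* Apply (3.1) and (3.2) conditionally on $T_b$.

*Proof of (P2).* Let $t=\pm(t_{b'}-t_b)=O(R^{-b})$. The block of $R^{-u}G_{t,1}R^u$ from $E_j$ to $E_i$ vanishes for $i>j$. For $i\le j$ it has norm $\lesssim|t|^{j-i}R^{u_j-u_i}\lesssim1$. Hence $Z(t_b,u)$ and $Z(t_{b'},u)$ have comparable covariances. By (3.3),
$$\sigma(\mathcal E^R_b-\mathcal E^R_{b'})(u)=\mathbf I\big(T_{b'};X+Z(t_b,u)\mid T_b\big)+O(1).$$
This mutual information lies in $[0,d(b'-b)\sigma]$. It is nonincreasing in $u$ by data processing.

*Proof of (P3).* We use two standard facts. Let $g>0$ be integrable, let $Y$ have a bounded density, and let $Z'$ be independent of $Y$ with law $\mu$. Then
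$$h(Y)+\mathbb E\log g(Y)\le\log\int g,\tag{5.1}$$
$$h(Y)+\mathbb E\log g(Y)\le h(Y+Z')+\mathbb E\log(g*\mu)(Y+Z').\tag{5.2}$$
The first is Jensen's inequality. The second says that relative entropy does not increase under convolution with $\mu$.

Fix an integer $0\le a<m$, and let $u=u_{a-c,c}$. Then $u_1=a$ and $u\le a\mathbf w$. Let $Z=Z(t_m,u)$, and let $Z'$ be independent with law $\mu_a$. Given $T$, the sum $Z+Z'$ has the law of $Z(t_m,u+e_1)$. Also $\mathbb E|Z|_{T_a}\lesssim1$ and $\mathbb E|Z'|_{\tau'}\lesssim1$ for $\tau'\in\mathcal P_{a+1}$, where the last norm does not depend on $\tau'$.

Condition on $T$, and apply (5.2) with $Y=X+Z$ and $g=g_\alpha$, where $\alpha=T_{a+1/2}$. Use Lemma 4.2, and then remove the noise from the arguments of $g_\alpha$ and $\tilde g_\alpha$ by (2.1) and (4.1). This gives
$$\mathbb E\log g_\alpha(X)\le\mathbb E\log\tilde g_\alpha(X)+\sigma\nabla_{e_1}\mathcal E_m^R(u)+O(1).$$
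By the construction of the chain, $\log g_{T_a}(X)\le\log g_\alpha(X)+O(\log K)$, and
$$\mathbb E\log\frac{\tilde g_\alpha(X)}{g_{T_{a+1}}(X)}=\mathbf H(T_{a+1}\mid\alpha,X)\le\mathbf H(T_{a+1}\mid T_a,X).$$
Summing over $a$, we obtain
$$\mathbb E\log g_{\tau_0}(X)-\mathbb E\log g_T(X)\le\mathbf H(T\mid X)+\sigma\sum_{a=0}^{m-1}\nabla_{e_1}\mathcal E_m^R(u_{a-c,c})+o(\sigma).\tag{5.3}$$
Moreover, by data processing and (3.3),
$$\mathbf H(T\mid X)\le\mathbf H(T)-\mathbf I(T;X+Z_I)=\mathbf H(T)+\sigma\mathcal E_m^R(0)+O(1).\tag{5.4}$$

At the top scale, the choice of $X$ and (4.1) give
$$\log\|f_{\tau_0}\|_p=\mathbb E\log|f_{\tau_0}(X)|+\tfrac1ph(X)\le\tfrac12\mathbb E\log g_{\tau_0}(X)+\tfrac1ph(X+Z_I)+O(1).\tag{5.5}$$

At the bottom scale, let $Z=Z(t_m,m\mathbf w)$, so that $G_TZ$ is a standard Gaussian. Apply the discrete form of (5.1) to $T$. Then apply (5.1) to $X+Z$ and $g_T^{p/2}$, conditionally on $T$. With (4.1), this gives
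$$\begin{aligned}\frac1q\log\sum_\theta\|f_\theta\|_p^q&\ge\frac1q\mathbf H(T)+\mathbb E\log\|f_T\|_p\\&\ge\frac1q\mathbf H(T)+\frac12\mathbb E\log g_T(X)+\frac1ph(X+Z\mid T)-O(1).\end{aligned}\tag{5.6}$$

Subtract (5.6) from (5.5). By Proposition 4.1(a), the left side is at least $m\Gamma\sigma-O(1)$. Insert (5.3) and (5.4). The coefficient of $\mathbf H(T)$ is then $\frac12-\frac1q\ge0$, and $\mathbf H(T)\le dm\sigma$. Dividing by $\sigma$ and letting $R\to\infty$ proves (P3).

*Proof of (P4).* Let $u=u_{a,c}$. We work conditionally on $T_a$ and on the tuple $(\alpha_0,\dots,\alpha_d)$ chosen at level $a$. Given $T_a$, the tuple takes $K^{O(1)}$ values. So on average, conditioning on it changes entropies by $o(\sigma)$.

Put
$$X'=R^{-c}G_{T_a}X+Z_I,\qquad Y=X'+Z_{(1+R^2)I},\qquad s=R^a(t_{a+1}-t_a).$$
For a discrete variable $\xi$ and a subspace $W$ determined by $\xi$, write
$$\Delta(W\mid\xi)=h(X'+Z_{I+R^2P_W}\mid\xi)-h(X'+Z_I\mid\xi).$$
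Write $\Delta(W)$ for the same quantity without conditioning on $\xi$.

The map $R^{-c}G_{T_a}$ sends $Z(t_{a+1},u+v)$ to $Z(s,v)$, and $Z(t_a,u+v)$ to $Z(0,v)$. The covariances of $Z(s,0)$, $Z(s,e_j)$ and $Z(s,\mathbf 1)$ are comparable to $I$, $I+R^2P_{E_j(s)}$ and $R^2I$, respectively. By (3.3), after averaging over $T_a$ and the tuple, we have up to errors $o(\sigma)$
$$\Delta(E_j(s)\mid s)=\sigma\nabla_{e_j}\mathcal E_{a+1}(u),\quad\Delta(E\mid s)=\sigma\nabla_{\mathbf 1}\mathcal E_{a+1}(u),\quad\Delta(E)=\sigma\nabla_{\mathbf 1}\mathcal E_a(u).\tag{5.7}$$

Proposition 3.1 needs $d+1$ points at once, so we sample all the branches of the chain. The index $\iota$ is independent of $X'$. Hence we can construct $\mathbf s=(s_0,\dots,s_d)$, with entries conditionally independent given $X'$, such that $(X',s_i)$ has the law of $(X',s)$ given $\iota=i$. The points $s_i$ span a simplex of volume at least $K^{-d}$.

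Let $\eta=\mathbf I(\mathbf s;X'\mid Y)=\mathbf H(\mathbf s\mid Y)-\mathbf H(\mathbf s\mid X')$. Then
$$\eta\le\sum_i\mathbf I(s_i;X'\mid Y)=(d+1)\,\mathbf I(s;X'\mid Y)=(d+1)\big[\Delta(E\mid s)-\Delta(E)\big]+O(1).\tag{5.8}$$
The first step uses conditional independence. The second uses that $\iota$ is a function of $s$ and is independent of $(X',Y)$. For the third, write
$$\mathbf I(s;X'\mid Y)=[h(Y\mid s)-h(X'\mid s)]-[h(Y)-h(X')]$$
and use (3.3). This applies because $X'$ already contains a standard Gaussian independent of $(X,s)$.

If $W$ is determined by $s_i$, then
$$\Delta(W\mid\mathbf s)-\Delta(W\mid s_i)=\mathbf I(\mathbf s;X'+Z_I\mid s_i)-\mathbf I(\mathbf s;X'+Z_{I+R^2P_W}\mid s_i).$$
By data processing this is nonnegative, and it is at most
$$\mathbf I(\mathbf s;X'\mid s_i)-\mathbf I(\mathbf s;Y\mid s_i)=\mathbf I(\mathbf s;X'\mid Y,s_i)\le\eta.$$

Now apply Proposition 3.1 to the law of $X'$ given $\mathbf s$, and take expectations. In the $i$-th term, replace conditioning on $\mathbf s$ by conditioning on $s_i$. This costs at most $C\eta$, with $C$ independent of $m$. The average over $i$ then amounts to conditioning on $s$. Average over $T_a$ and the tuple, insert (5.7) and (5.8), divide by $\sigma$, and let $R\to\infty$. This proves (P4). ∎

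## 6. Proof of Theorem A

It remains to show that (P1)–(P4), for arbitrarily large $m$, force $\Gamma\le\gamma$. In this section implicit constants are independent of $m$.

**Step 1: moving the conditioning to the current scale.** All sums in this step run over $0\le a<m$. By (P1), replacing $u_{a-c,c}$ by $u_{a,c}$ in (P3) costs $O(c)$. Telescoping gives
$$\mathcal E_m(0)+\sum_a\nabla_{e_1}\mathcal E_m(u_{a,c})=\mathcal E_m(m\mathbf w)-\sum_a(\nabla_{\mathbf w}-\nabla_{e_1})\mathcal E_m(u_{a,c})+O(c).$$
The points $u_{a,c}+e_1\le u_{a,c}+\mathbf w$ have gap at most $a+1$. So (P2) gives
$$(\nabla_{\mathbf w}-\nabla_{e_1})\mathcal E_m(u_{a,c})\ge(\nabla_{\mathbf w}-\nabla_{e_1})\mathcal E_{a+1}(u_{a,c}).$$
It also gives $\mathcal E_{a+1}(u_{a,c})\le\mathcal E_a(u_{a,c})$, and hence
$$\mathcal E_m(m\mathbf w)=\sum_a\big[\mathcal E_{a+1}(u_{a+1,c})-\mathcal E_a(u_{a,c})\big]+O(c)\le\sum_a\nabla_{\mathbf w}\mathcal E_{a+1}(u_{a,c})+O(c).$$
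Insert these three relations into (P3). The coefficient of $\mathcal E_m(m\mathbf w)$ is $\frac12-\frac1p\ge0$, so
$$m\Gamma\le\Big(\frac12-\frac1q\Big)dm+\sum_a\Big(\frac12\nabla_{e_1}-\frac1p\nabla_{\mathbf w}\Big)\mathcal E_{a+1}(u_{a,c})+O(c).\tag{6.1}$$

**Step 2: averaging.** Let $M=\lfloor\sqrt m\rfloor$. By (P1) and a diagonal argument, along a subsequence $m\to\infty$ the limits
$$\Lambda_b(v)=\lim\frac1{mM}\sum_{a=0}^{m-b-1}\sum_{c=0}^{M-1}\nabla_v\mathcal E_{a+b}(u_{a,c})$$
exist for all integers $b\ge0$ and all $v\in\mathbb Z^k$. Bounded changes to the ranges of summation do not affect them.

We claim that $\Lambda_b(v)$ is independent of $b$ for $b\ge\operatorname{gap}(v)$. Let $D_a=\mathcal E_{a+b}-\mathcal E_{a+b+1}$ and $r=\max_j|v_j|$. By (P2),
$$|\nabla_vD_a(u_{a,c})|\le D_a(u_{a,c-r})-D_a(u_{a,c+r}).$$
The sum of the right side over $0\le c<M$ telescopes and is at most $2rd$. Since $M\to\infty$, the claim follows. Call the common value $\Lambda(v)$.

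We have $\Lambda(0)=0$. By (P1), $\nabla_{e_j}\Lambda(v)$ is nonincreasing in $v_i$ for $i\ne j$. Shifting $c$ by one, or shifting $a$ and $b$ by one in opposite directions, gives
$$\Lambda(v+\mathbf 1)=\Lambda(v)+\Lambda(\mathbf 1),\qquad\Lambda(v+\mathbf w)=\Lambda(v)+\Lambda(\mathbf w).\tag{6.2}$$

**Step 3: $\Lambda$ is linear.** We show by induction on $j$ that $\rho_j=\nabla_{e_j}\Lambda$ is constant.

For $i<j$ we have $\nabla_{e_i}\rho_j=\nabla_{e_j}\rho_i=0$. So $\rho_j$ does not depend on $v_1,\dots,v_{j-1}$. By (6.2) it has period $\mathbf w-j\mathbf 1$, and therefore also period $(0,\dots,0,1,2,\dots,k-j)$. Since it is monotone in each of $v_{j+1},\dots,v_k$, it does not depend on these variables either. Finally, it has period $\mathbf 1$, so it does not depend on $v_j$.

**Step 4: conclusion.** Average (P4) over $a$ and $c$, and pass to the limit. The term with $C_*$ becomes $\sum_j\Lambda(e_j)-\Lambda(\mathbf 1)$, which vanishes by Step 3. The term with $C'$ becomes $\Lambda_1(\mathbf 1)-\Lambda_0(\mathbf 1)$, which vanishes by Step 2. Since $\sum_jj\Lambda(e_j)=\Lambda(\mathbf w)$, we obtain
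$$\tfrac12\Lambda(e_1)-\tfrac1p\Lambda(\mathbf w)\le\kappa.$$
Now average (6.1) over $0\le c<M$, divide by $m$, and pass to the limit. By (3.4),
$$\Gamma\le\Big(\frac12-\frac1q\Big)d+\kappa\le\gamma .$$
This contradicts $\Gamma>\gamma$. Together with Lemma 2.3, it proves Theorem A. ∎

## 7. Proof of Theorem B

That $V^t$ is closed under differentiation is a classical property of fundamental forms (see [10]). We recall the proof. Let $2\le j\le k$. Extend a given $x\perp O_{j-1}(t)$ locally to a smooth field orthogonal to $O_{j-1}$. For $1\le i\le j-1$, differentiating $\langle x,(s\cdot\nabla)^i\Psi\rangle=0$ gives
$$\langle\partial_lx,(s\cdot\nabla)^i\Psi\rangle=-\langle x,\partial_l(s\cdot\nabla)^i\Psi\rangle.$$
The cases $i\le j-2$ show that $\partial_lx\perp O_{j-2}$. The case $i=j-1$ then gives
$$\partial_{s_l}\langle x,(s\cdot\nabla)^j\Psi\rangle=-j\langle\partial_lx,(s\cdot\nabla)^{j-1}\Psi\rangle\in V^t_{j-1}.$$
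Also, $V_1^t$ contains all linear forms because $\Psi$ is an immersion.

For $j<k$, let $\pi_j(t)$ be the orthogonal projection onto $O_j(t)\cap O_{j-1}(t)^\perp$. Let $\pi_k(t)$ be the orthogonal projection onto $O_{k-1}(t)^\perp$. These projections are continuous in $t$. So the maps
$$\Phi^t(s)=\sum_{j=1}^k\frac1{j!}\pi_j(t)(s\cdot\nabla)^j\Psi(t),\qquad t\in[0,1]^d,$$
form a compact family. The components of $\Phi^t$ span $V_1^t\oplus\dots\oplus V_k^t$. Hence $\Gamma(\Phi^t)\le\gamma_*$ by Theorem A.

For a cube with corner $t$ and side $r$, consider the affine map $\xi\mapsto\sum_jr^{-j}\pi_j(t)(\xi-\Psi(t))$. By Taylor's theorem it sends $\Psi(t+rs)+O(\delta^k)$ to $\Phi^t(s)+O(r+(\delta/r)^k)$. Lemma 2.1 completes the proof. ∎

## 8. Proof of Theorem C

**Upper bound.** Take $p=q=2s$ and a dyadic $\delta$ with $N<1/\delta\le2N$. Apply Theorem A to the functions $y\mapsto e^{2\pi i\langle y,\Phi(\delta x)\rangle}\psi(y/\lambda)$, for $x\in\{1,\dots,N\}^d$, and let $\lambda\to\infty$. By periodicity and orthogonality, $J_s(N)\lesssim_\epsilon N^{d+2s\gamma+\epsilon}$. Finally, $d+2s\gamma=\beta_{\mathbb R}$.

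**Lower bound.** Let $L\subset H$ be rational, of dimensions $l$ and $h$. Choose $d$ independent integer vectors, the first $l$ spanning $L$ and the first $h$ spanning $H$. Let $u$, $v$ and $w$ denote integer combinations of the first $l$, the next $h-l$ and the last $d-h$ of these vectors, with coefficients at most $cN$ in absolute value.

Fix an integer point $x_*$ near the centre of $[1,N]^d$, and consider
$$x_i=x_*+w+v_i+u_i,\qquad y_i=x_*+w+v_i+u_i'.$$
By translation invariance, the equations become $\sum_iP(v_i+u_i)=\sum_iP(v_i+u_i')$ for $P\in V$. They hold automatically for $P\in V_j^{L,H}$.

Complete each $V_j^{L,H}$ to $V_j$ using components of $\Phi$. The vector of left sides for these added forms takes $O(N^{\mathcal K(L,H)})$ values. By Cauchy–Schwarz, each of the $\asymp N^{d-h+s(h-l)}$ choices of $(w,v_1,\dots,v_s)$ gives $\gtrsim N^{2sl-\mathcal K(L,H)}$ solutions. Hence $J_s(N)\gtrsim N^{\beta_{\mathbb Q}}$.

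**Part 1.** The number $\dim(V_j/V_j^{L,H})$ is the rank of the map $P\mapsto(\partial_vP|_H)_{v\in L}$. So $\mathcal K(L,H)$ is lower semicontinuous in $(L,H)$. For monomial $V$ it is invariant under diagonal changes of variables. Under $\operatorname{diag}(\lambda^2,\lambda^4,\dots,\lambda^{2^d})$, the Plücker coordinates have distinct weights, so every subspace converges to a coordinate subspace as $\lambda\to\infty$. Passing to this limit preserves $L\subset H$ and does not increase $\mathcal K(L,H)$.

**Part 2.** Pairs with $H\ne\mathbb R^2$ contribute at most $2s$. For $H=\mathbb R^2$, the choices $L=0$ and $L=\mathbb R^2$ give $2s$ and $4s-\mathcal K(V)$. A line $L=\ker\lambda$ gives $3s-\mathcal K(V)+\frac12j(j+1)$, where $j$ is maximal with $\lambda^j\in V$.

Suppose $L$ is irrational. Then some automorphism of $\mathbb C$ sends $\lambda$ to a nonproportional form, whose first $j$ powers also lie in $V\otimes\mathbb C$. Thus $\dim V_i\ge2$ for $1\le i\le j$, and $\mathcal K(V)\ge j(j+1)$. The contribution of $L$ is then at most the mean of $2s$ and $4s-\mathcal K(V)$.

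**Part 3.** Let $r=2d-\dim H-\dim L$, so that $d-\dim H\le r/2$. The contribution of $(L,H)$ minus $2sd-\mathcal K(V)$ equals
$$(d-\dim H)+\mathcal K(V)-\mathcal K(L,H)-sr.$$
This is zero if $r=0$. If $r=1$, then $H=\mathbb R^d$ and $L$ is a hyperplane, so $\dim V_j^{L,H}\le1$ and the expression is at most $\frac12k(k+1)-s\le0$. If $r\ge2$, it is at most $\frac r2(1+\mathcal K(V)-2s)\le0$. ∎
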